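\documentclass[reqno,11pt]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\paren}[1]{\left(#1\right)}
\newcommand{\lx}{\lessapprox}
\newcommand{\gx}{\gtrapprox}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spn}{span}

\title{A short proof of the distinct distances bound in \texorpdfstring{$\R^3$}{R3}}
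\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By counting congruent triangles, we give a short proof of the theorem of Tidor, Yu, and Zakharov that every $N$-point set in $\R^3$ has at least $N^{2/3-o(1)}$ distinct distances.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How few distinct distances can occur among $N$ points of Euclidean space? Erd\H{o}s raised this question in 1946 \cite{Erd46}. The expected answer is given by the grid, which has about $N/\sqrt{\log N}$ distances in the plane and about $N^{2/3}$ in three dimensions.

In the plane, Guth and Katz \cite{GK15} proved a lower bound of order $N/\log N$. In $\R^3$, work of Aronov--Pach--Sharir--Tardos \cite{APST04} was followed by a recursion of Solymosi--Vu \cite{SV08} which turns the planar bound into $N^{3/5-o(1)}$. The correct exponent was reached by Tidor, Yu, and Zakharov \cite{TYZ26}, who obtained $N^{2/3-\varepsilon}$ distances with $\varepsilon=O(\sqrt{\log\log N/\log N})$. A subsequent preprint of OpenAI \cite{OAI26} gives the bound $c_dN^{2/d}$ in every dimension $d\geq3$. Both proofs are long, and both develop a substantial amount of new algebraic geometry.

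In this paper we prove the Tidor--Yu--Zakharov theorem by a different and much shorter argument. It gives the slightly smaller error $\varepsilon=O(1/\sqrt{\log N})$, though not the constant-factor bound of \cite{OAI26}.

\begin{theorem}\label{thm:main}
There is an absolute constant $K$ such that every set of $N\geq2$ points in $\R^3$ has at least $N^{2/3}\exp(-K\sqrt{\log N})$ distinct distances.
\end{theorem}

\subsection{Earlier arguments in \texorpdfstring{$\R^3$}{R3}}
Both existing proofs follow Elekes--Sharir \cite{ES11} and Guth--Katz in counting pairs of segments of equal length. In suitable coordinates the rigid motions taking $p$ to $q$ form a 3-flat in $\R^6$ \cite{BES19}, and equal lengths correspond to intersecting flats. One then faces three problems. The flats may concentrate in varieties of high degree; excluding this takes a theory of approximate complete intersections and of varieties ruled by flats. The points may concentrate on cones of high degree; this is the subject of \cite[Part II]{TYZ26} and of the sparse-cones theorem of \cite{OAI26}. Finally, there may be many \emph{very rich} rigid motions, which map far more than $N^{2/3}$ points of the set back into the set.

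\subsection{New ideas}
We count pairs of congruent \emph{triangles} instead. Once a vertex $p$ of the first triangle and the corresponding vertex $q$ of the second are fixed, this is a question about intersecting lines in three dimensions. The Guth--Katz incidence theorem, used as a black box, turns out to give exactly the exponent $2/3$. The first problem above disappears, and the second arises only for cones of degree 2.

The price is that we need a sharp count of very rich motions. Throughout, a \emph{rigid motion} is an isometry of $\R^3$ of either orientation. For a finite set $\cP\subset\R^3$ and a rigid motion $g$, put
\[X_g=\{(p,q)\in\cP\times\cP:g(p)=q\}\subset\R^6.\]
Say that $g$ is \emph{$k$-rich} if $|X_g|\geq k$, and \emph{nondegenerate} if every 2-flat contains fewer than half of the points of $X_g$. We write $A\lesssim B$ for $A=O(B)$, and $A\lx B$ for $A\leq\exp(O(\sqrt{\log N}))B$, always with absolute constants.

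\begin{theorem}\label{thm:rich}
Every set of $N$ points in $\R^3$ has a subset $\cP$ of size $|\cP|\gx N$ such that, for all $k\geq1$, the number of nondegenerate $k$-rich rigid motions of $\cP$ is $\lx N^4/k^3$.
\end{theorem}

For comparison, \cite[Section 7.3]{TYZ26} bounds the number of very rich motions by $(N^2\log N/k)^{3/2}$ under a non-concentration hypothesis, and \cite{OAI26} bounds the sum of $|X_g|^2$ over them by $O(N^{10/3})$ for sets with few distances. We need the sum of $|X_g|^3$. The key observation is that a motion matching two tetrahedra is a \emph{hypergraph joint} in the sense of Chao and Yu \cite{CY24}.

Several ingredients have precedents. Rudnev \cite{Rud12} used the Guth--Katz theorem to count congruent triangles in the plane, and Tao \cite{Tao11} observed that it applies to rotations of the sphere. The threshold $N^{2/3}$ for very rich motions and the use of Beck's theorem to dispose of collinear points come from \cite{TYZ26}. Counting rich transformations through nearby matched points is an idea of Solymosi and Tardos \cite{ST07}. Our nondegeneracy condition is modeled on that of Elekes and T\'oth \cite{ET05}, and our partition is a simple relative of those of Matou\v{s}ek and Pat\'akov\'a \cite{MP15}.

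No result of \cite{TYZ26} or \cite{OAI26} is used. Beyond textbook facts, we quote only the theorems of Guth--Katz, Beck's theorem, and polynomial partitioning on a variety. The case of the Chao--Yu theorem that we need is proved in Appendix~\ref{sec:appendix}.

\section{Proof overview}

This section is only a guide to the argument. Section~\ref{sec:motions} then sets up two systems of coordinates, one for each part of the proof. Throughout the paper we assume, as we may, that $N$ is sufficiently large.

\subsection{Part I: rich rigid motions}
The joints theorem shows that $O(s^4)$ rigid motions carry four non-coplanar points of one $s$-point set into another. Suppose that we cut $\cP$ into about $k$ cells of size $s=N/k$, so that a $k$-rich motion matches four points in each of about $k$ pairs of cells. There are $k^2$ pairs of cells. If the matched quadruples are not coplanar, the number of $k$-rich motions is thus $O(k^2s^4/k)=O(N^4/k^3)$.

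A nondegenerate motion can still look planar or linear inside a small cell. We therefore use nested partitions (Section~\ref{sec:partition}) and take the third and fourth vertices of the tetrahedron from larger cells. This has a cost, but planes and lines meet few cells, which lets us take the other vertices from smaller cells. In Section~\ref{sec:rich} we check that the gain covers the cost.

\subsection{Part II: congruent triangles}
Suppose that $\cP$ has $D$ distances, all equally common. For fixed $p,q\in\cP$ there are $L\approx N^2/D$ pairs $(p',q')$ with $\norm{p-p'}=\norm{q-q'}$. Each pair defines a line in $\PP^3_\R$, and two lines meet exactly when the corresponding triangles at $p$ and $q$ are congruent. The third side of a triangle has only $D$ possible lengths, so on average over $p$ and $q$ at least about $L^2/D$ pairs of lines meet. The Guth--Katz bound for this number is about $L^{3/2}$. Hence $L\lx D^2$, that is, $N^2\lx D^3$.

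The Guth--Katz bound can fail when many lines share a point, a plane, or a regulus. Such points and planes are very rich motions, and Theorem~\ref{thm:rich} accounts for them. Such reguli come from quadric cones, which we avoid in Section~\ref{sec:prelim}. Section~\ref{sec:main} carries out the count.

\section{The space of rigid motions}\label{sec:motions}

The graph $\Gamma_g=\{(p,g(p)):p\in\R^3\}$ of a rigid motion is a 3-flat in $\R^6$. Call two points $(p,q),(p',q')\in\R^6$ \emph{compatible} if $\norm{p-p'}=\norm{q-q'}$. Any two points of $\Gamma_g$ are compatible.

\subsection{Tetrahedra and joints}

\begin{proposition}\label{prop:tetra}
Let $X_1,\ldots,X_4\subset\R^6$ be finite. The number of rigid motions whose graph contains affinely independent points $x_1\in X_1,\ldots,x_4\in X_4$ is $\lesssim\prod_{i=1}^4|X_i|^{1/2}$.
\end{proposition}

We deduce this from the following special case of the hypergraph joints theorem.

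\begin{theorem}[Chao--Yu \cite{CY24}]\label{thm:joints}
Let $\cF_1,\ldots,\cF_4$ be finite sets of 3-flats in $\R^6$. Call $z\in\R^6$ a \emph{joint} if there is a basis $(e_{ij})$ of $\R^6$, indexed by the unordered pairs from $\{1,2,3,4\}$, such that $z+\spn\{e_{ij}:j\neq i\}\in\cF_i$ for each $i$. Then there are $\lesssim\prod_{i=1}^4|\cF_i|^{1/2}$ joints.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:tetra}]
There are finitely many such motions, and we count each orientation separately. After applying a generic orthogonal map of that orientation to all second coordinates, we may assume that each motion has the form $g(p)=Rp+t$ with $R+I$ invertible. We use Cayley coordinates, as in \cite{BES19,TYZ26}. The matrix $S=(R-I)(R+I)^{-1}$ is skew-symmetric, so it is the cross product with some $\sigma\in\R^3$. The point $z_g=(\sigma,(I-S)t)\in\R^6$ determines $g$, and $g(p)=q$ holds exactly when $z_g$ lies on the 3-flat
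\[F_{pq}=\{(\sigma,v):v=q-p-\sigma\times(p+q)\}.\]

Suppose that $x_i=(p_i,q_i)$ are affinely independent points of $\Gamma_g$. Then the four points $w_i=p_i+q_i=(R+I)p_i+t$ are affinely independent. For $i<j$, put $e_{ij}=(w_j-w_i,\,w_i\times w_j)$. These six vectors are the wedge products $(1,w_i)\wedge(1,w_j)$, so they form a basis of $\bigwedge^2\R^4\cong\R^6$. The direction space of $F_{p_iq_i}$ is $\{(\sigma,w_i\times\sigma):\sigma\in\R^3\}$, which contains the three basis vectors involving the index $i$. Thus $z_g$ is a joint of the families $\cF_i=\{F_{pq}:(p,q)\in X_i\}$, and Theorem~\ref{thm:joints} applies.
\end{proof}

\subsection{Triangles and lines}
We recall the Klein correspondence (see, e.g., \cite{PW01}). Pl\"ucker coordinates identify the lines of $\PP^3_\R$ with the points $[u:v]\in\PP^5_\R$ satisfying $u\cdot v=0$, and two lines meet if and only if $u\cdot v'+u'\cdot v=0$. The lines through a given point, or in a given plane, correspond to a 3-dimensional subspace of $\R^6$ on which $u\cdot v$ vanishes. A \emph{regulus} is a smooth doubly ruled quadric surface. Each of its two rulings corresponds to a smooth conic, cut out by $u\cdot v=0$ in a plane of $\PP^5_\R$.

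For nonzero $a,b\in\R^3$ with $\norm a=\norm b$, let $\ell_{ab}$ be the line with Pl\"ucker coordinates $[a+b:b-a]$. It determines $(a,b)$ up to a scalar.

\begin{proposition}\label{prop:lines}
These lines have the following properties.
\begin{enumerate}[(i)]
\item $\ell_{ab}$ meets $\ell_{a'b'}$ if and only if $\norm{a-a'}=\norm{b-b'}$.
\item For each point or plane $f$ of $\PP^3_\R$ there is $U_f\in O(3)$ such that $\ell_{ab}$ is incident to $f$ if and only if $U_fa=b$. The map $f\mapsto U_f$ is injective.
\item For each regulus, the pairs $(a,b)$ with $\ell_{ab}$ in the regulus lie in the union of two 3-dimensional subspaces of $\R^6$, on neither of which $\norm b^2-\norm a^2$ vanishes identically.
\end{enumerate}
\end{proposition}

\begin{proof}
With $(u,v)=(a+b,b-a)$ we have $u\cdot v=\norm b^2-\norm a^2$ and $u\cdot v'+u'\cdot v=2(b\cdot b'-a\cdot a')$. This gives (i) and (iii). For (ii), a 3-dimensional subspace on which $\norm a=\norm b$ contains no nonzero vector $(0,b)$, so it is the graph of an orthogonal map. Injectivity holds because $f$ is determined by the lines incident to it.
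\end{proof}

\section*{Part I. Rich rigid motions}

This part proves Theorem~\ref{thm:rich}. Section~\ref{sec:partition} selects the subset $\cP$ together with a sequence of partitions of it, and Section~\ref{sec:rich} applies Proposition~\ref{prop:tetra} inside the cells. In both sections we set
\[d=\big\lceil\exp\big(\sqrt{\log N}\,\big)\big\rceil.\]
The notation $\lx$ absorbs any fixed power of $d$, as well as any product of $O(\sqrt{\log N})$ bounded factors.

\section{Nested partitions}\label{sec:partition}

Consider a sequence of partitions of a set $\cP\subset\R^3$, indexed by \emph{levels} $0,\ldots,h$, each refining the one before. We call the parts \emph{cells}. A \emph{box} of level $i$ is a product $Q=C\times C'$ of two cells of level $i$, and its \emph{children} are the boxes of level $i+1$ inside it. The box is \emph{flat} if $C$ lies in a plane and $C'$ lies in a plane.

\begin{proposition}\label{prop:partition}
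Every set of $N$ points in $\R^3$ has a subset $\cP$ with $|\cP|\gx N$ and such a sequence of partitions with $h\lesssim\sqrt{\log N}$, starting with $\{\cP\}$ and ending with singletons, for which the following holds. There are numbers $d\leq r_i\lesssim d^3$, for $0\leq i<h$, such that each cell of level $i\leq h$ has $\lx s_i$ points, where
\[s_i=N/(r_0r_1\cdots r_{i-1}).\]
Moreover, for every box $Q=C\times C'$ of level $i<h$, every rigid motion $g$, and every $y\in\R^6$:
\begin{enumerate}[(a)]
\item $\Gamma_g$ meets $\lesssim r_i$ children of $Q$;
\item if $Q$ is not flat, then each 2-flat in $\Gamma_g$ meets $\lesssim r_i^{2/3}$ children of $Q$;
\item each line in $\Gamma_g$ meets $\lesssim d$ children of $Q$;
\item if $C$ has three collinear points, then $\lesssim r_i^2/d$ children of $Q$ contain a point compatible with $y$.
\end{enumerate}
\end{proposition}

We use polynomial partitioning in the following form. Here $Z(f)$ is the zero set of $f$.

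\begin{theorem}[{Walsh \cite[Theorems 1.1 and 1.5]{Wal20}}]\label{thm:walsh}
Let $V\subseteq\CC^n$, $n\leq6$, be an irreducible variety of dimension $\delta$ and degree $e$, and let $M$ be a positive integer.
\begin{enumerate}
\item Suppose that $V$ is a component of the common zero set of some polynomials of degree at most $M$, and let $C\subset V\cap\R^n$ be finite. Then there is a real polynomial $f$ of degree $O(M)$, not vanishing identically on $V$, such that each connected component of $\R^n\setminus Z(f)$ contains $\lesssim|C|/(eM^\delta)$ points of $C$.
\item For every real polynomial $f$ of degree at most $M$, the set $V\cap\R^n$ meets $\lesssim eM^\delta$ connected components of $\R^n\setminus Z(f)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:partition}]
We build the levels one at a time, discarding points as we go. A discarded point is removed from the cells of all levels, and empty cells are dropped. Each cell $C$ of the current level $i$ lies in an irreducible variety $V_C\subseteq\CC^3$. These varieties have a common dimension $\delta$ and a common degree $e\lesssim d^{3-\delta}$, and each is a component of the zero set of some polynomials of degree $O(d)$. Initially $i=0$ and there is one cell, with $V_C=\CC^3$.

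While $\delta\geq1$, apply Theorem~\ref{thm:walsh}(1) with $d\leq M\lesssim d$ to each current cell $C$, obtaining a polynomial $f_C$. There are two cases.

\emph{Splitting.} Suppose that at least half of the remaining points lie off the zero set $Z(f_C)$ belonging to their own cell. Discard the other points, and form level $i+1$ by cutting each $C$ along the connected components of $\R^3\setminus Z(f_C)$. The new cells inherit the variety $V_C$. Set $r_i=ed^\delta$, so that the largest cell shrinks by a factor $\gtrsim r_i$.

\emph{Descending.} Otherwise we stay at level $i$. By B\'ezout's theorem, the components of $V_C\cap Z(f_C)$ have dimension $\delta-1$ and total degree $\lesssim ed\lesssim d^{4-\delta}$. In each cell keep only the points on the component containing the most points, and make this component the new $V_C$. Then keep only the cells for which $\deg V_C$ takes one value, chosen to retain the most points. A fraction $\gtrsim d^{-6}$ of the points remains. A surface produced in this way is defined by a factor of $f_C$, and a curve is a component of the intersection of such a surface with $Z(f_C)$, so the conditions on $V_C$ persist.

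Some point always remains, so we split $h\lesssim\log N/\log d\lesssim\sqrt{\log N}$ times. After the third descent we have $\delta=0$, and the cells are singletons. The final set satisfies $|\cP|\gtrsim2^{-h}d^{-18}N\gx N$, and each cell of level $i$ has at most $O(1)^is_i\lx s_i$ points.

It remains to check (a)--(d). Let $V_C,f_C,V_{C'},f_{C'}$ be the data used when level $i$ was split. If $(p,g(p))\in Q$, then the polynomial $f=f_C\cdot(f_{C'}\circ g)$ is nonzero at $p$, and the component of $\R^3\setminus Z(f)$ containing $p$ determines the child containing $(p,g(p))$. Theorem~\ref{thm:walsh}(2) applied to $V_C$ gives (a), and applied to a line it gives (c).

In (b), by symmetry we may assume that $C$ is not coplanar. Now $p$ lies in the intersection of $V_C$ with a fixed plane. The components of this intersection have dimension $\delta-1$ and total degree at most $e$. The number of children met is therefore $\lesssim ed^{\delta-1}=r_i/d\lesssim r_i^{2/3}$.

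In (d), write $y=(p_0,q_0)$. The quadric $\norm{p-p_0}^2=\norm{q-q_0}^2$ does not contain $C\times C'$, since no sphere contains three collinear points. It therefore cuts the irreducible variety $V_C\times V_{C'}$ in components of dimension $2\delta-1$ and total degree at most $2e^2$. Distinct children of $Q$ lie in distinct components of $\{(p,q)\in\R^6:f_C(p)f_{C'}(q)\neq0\}$. By Theorem~\ref{thm:walsh}(2), the quadric meets $\lesssim e^2d^{2\delta-1}=r_i^2/d$ children.
\end{proof}

\section{Counting rich rigid motions}\label{sec:rich}

In this section we show that the set $\cP$ from Proposition~\ref{prop:partition} satisfies Theorem~\ref{thm:rich}.

\begin{definition}
The \emph{dimension} of a nonempty finite set $Y\subset\R^6$ is that of its affine span. We call $Y$ \emph{robust} if every proper affine subspace of its span contains fewer than half of its points. To \emph{trim} $Y$, repeatedly pass to its intersection with a proper affine subspace of its span containing at least half of its points, until the set is robust.
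\end{definition}

Trimming costs a factor of at most 2 for each dimension lost. A robust set of dimension 1 has at least three points, and $g$ is nondegenerate exactly when $X_g$ is robust of dimension 3.

\begin{proof}[Proof of Theorem~\ref{thm:rich}]
The proof has four steps.

\smallskip\noindent\textbf{Choosing three levels:}
Let $g$ be nondegenerate and $k$-rich. We define sets $Y_g(Q)\subseteq X_g\cap Q$ from the top down. Put $Y_g(\cP\times\cP)=X_g$. For a child $Q'$ of $Q$, obtain $Y_g(Q')$ by trimming $Y_g(Q)\cap Q'$; if this intersection is empty, so is $Y_g(Q')$. A point of $X_g$ \emph{survives} if it lies in $Y_g(Q)$ for a box $Q$ of level $h$. By induction from level $h$ upwards, a set $Y_g(Q)$ of dimension $j$ contains at least $2^{-j}|Y_g(Q)|$ survivors. In particular $g$ has at least $k/8$ survivors.

For a survivor $x$, let $Q_i$ be the box of level $i$ containing $x$. As $i$ goes from $0$ to $h$, the dimension of $Y_g(Q_i)$ decreases weakly from 3 to 0. Define levels $a\leq b\leq c<h$ as follows:
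\begin{itemize}
\item $c$ is the last level at which the dimension is at least 1;
\item $b$ is the last level at which the dimension is at least 2;
\item if $Q_b$ is flat then $a=b$; otherwise $a$ is the last level at which the dimension is 3.
\end{itemize}
Let $u,v$ be the powers of 2 with $u\leq|Y_g(Q_b)|<2u$ and $v\leq|Y_g(Q_a)|<2v$. We call $(a,b,c,u,v)$ the \emph{type} of $x$.

There are $\lx1$ types, so each $g$ has $\gx k$ survivors of its most common type. Fix a type, call survivors of this type \emph{marked}, and let $\cR$ be the set of nondegenerate $k$-rich motions for which it is a most common type. It suffices to prove that $|\cR|\lx N^4/k^3$.

\smallskip\noindent\textbf{Counting the boxes met by one motion:}
Fix $g\in\cR$ and a box $Q$ of level $i$ containing a marked point. Every child of $Q$ containing a marked point meets $Y_g(Q)$. By Proposition~\ref{prop:partition}(a), there are $\lesssim r_i$ such children. If $a<i<b$, then $Y_g(Q)$ has dimension 2, and $Q$ is not flat because it contains a non-flat box of level $b$. In this case (b) improves the bound to $\lesssim r_i^{2/3}$. If $b<i\leq c$, then $Y_g(Q)$ has dimension 1, and (c) improves the bound to $\lesssim d$. At the levels $a$ and $b$ themselves we just use $r_i\lesssim d^3\lx1$. Put
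\[W=\frac N{s_a}\paren{\frac{s_a}{s_b}}^{2/3}.\]
Multiplying over the levels, we find that the marked points lie in $\lx N/s_a$ boxes of level $a$, in $\lx W$ boxes of level $b$, and in $\lx Wd^{c-b}$ boxes of level $c+1$. A box of one of these levels contains at most $2v$, $2u$, and 1 marked points, respectively. Since there are $\gx k$ marked points,
\begin{equation}\label{eq:scales}
v\gx\frac{ks_a}N,\qquad u\gx\frac kW,\qquad d^{c-b}\gx\frac kW.
\end{equation}

From now on $Q$ denotes a box of level $c$, and $\cR_Q$ is the set of $g\in\cR$ having a marked point in $Q$. Sums over $Q$ range over the boxes with $\cR_Q\neq\emptyset$. Each child of $Q$ contains at most one marked point of $g$, so $Q$ contains $\lesssim r_c\lx1$ of them. Hence
\begin{equation}\label{eq:many-boxes}
k|\cR|\lx\sum_Q|\cR_Q|.
\end{equation}

\smallskip\noindent\textbf{Counting the motions that meet one box:}
For $i\in\{a,b\}$, let $Q_i$ be the box of level $i$ containing $Q$, and let $E_i(Q)$ be the set of points of $Q_i$ that are compatible with some point of $Q$. For $g\in\cR_Q$ we have $Y_g(Q_i)\subseteq E_i(Q)$, since $\Gamma_g$ meets $Q$.

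\begin{claim}\label{claim:one-box}
We have $|\cR_Q|\lesssim|Q|\,(|E_b(Q)|/u)^{1/2}\,(|E_a(Q)|/v)^{1/2}$.
\end{claim}

\begin{proof}
First suppose that $Q_b$ is not flat. Put $X_1=X_2=Q$. Form $X_3$ by keeping each point of $E_b(Q)$ with probability $1/u$, and $X_4$ by keeping each point of $E_a(Q)$ with probability $1/v$, all independently. Given $g\in\cR_Q$, choose distinct $x_1,x_2\in Y_g(Q)$. By robustness, at least $u/2$ points $x_3\in Y_g(Q_b)$ lie off the line $x_1x_2$, and for each of them at least $v/2$ points of $Y_g(Q_a)$ lie off the plane $x_1x_2x_3$. Thus Proposition~\ref{prop:tetra} counts $g$ with probability at least $(1-\exp(-1/2))^2$. Taking expectations and using the concavity of the square root gives the claim.

Now suppose that $Q_b=C\times C'$ is flat and $\cR_Q\neq\emptyset$, so that $a=b$ and $u=v$. For $g\in\cR_Q$ the set $Y_g(Q_b)$ is not collinear, so $C$ and $C'$ each span a plane and $g$ maps the first plane onto the second. At most four such motions have two given distinct points on their graph. Each $g\in\cR_Q$ has at least $u/2$ pairs of distinct points $(x,y)\in Q\times E_b(Q)$ on its graph. Hence $|\cR_Q|\lesssim|Q||E_b(Q)|/u$, as claimed.
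\end{proof}

\smallskip\noindent\textbf{Summing over the boxes:}
We next show that
\begin{equation}\label{eq:compatible}
\sum_Q|Q||E_i(Q)|\lx N^2s_i^2d^{b-c}\qquad\text{for }i\in\{a,b\}.
\end{equation}
Fix $y\in\cP\times\cP$. It suffices to show that the boxes $Q$ in the sum with $y\in E_i(Q)$ have total size $\lx s_i^2d^{b-c}$. They all lie in the box of level $i$ containing $y$, which settles the case $c=b$. If $c>b$, then for $g\in\cR_Q$ the set $Y_g(Q)$ is robust of dimension 1. So $Q$, and hence each of its ancestors, has three collinear points in its first factor and contains a point compatible with $y$. Applying Proposition~\ref{prop:partition}(d) at the levels $i,\ldots,c-1$, the number of such $Q$ is $\lx(s_i/s_c)^2d^{i-c}\leq(s_i/s_c)^2d^{b-c}$. Each has size $\lx s_c^2$, which proves \eqref{eq:compatible}.

By \eqref{eq:many-boxes}, Claim~\ref{claim:one-box}, the Cauchy--Schwarz inequality, and \eqref{eq:compatible},
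\[k|\cR|\lx\frac1{\sqrt{uv}}\Big(\sum_Q|Q||E_a(Q)|\Big)^{1/2}\Big(\sum_Q|Q||E_b(Q)|\Big)^{1/2}\lx\frac{N^2s_as_b}{v^{1/2}u^{1/2}d^{c-b}}.\]
Finally we insert \eqref{eq:scales}. As $W^{3/2}=(N/s_a)^{3/2}s_a/s_b$, this gives
\[k|\cR|\lx N^2s_as_b\paren{\frac N{ks_a}}^{1/2}\paren{\frac Wk}^{3/2}=\frac{N^4}{k^2}.\qedhere\]
\end{proof}

\section*{Part II. Congruent triangles}

This part deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:rich}. Section~\ref{sec:prelim} puts the Guth--Katz theorem in a convenient form and selects the segments that we will use. Section~\ref{sec:main} counts the triangles that these segments span.

\section{Geometric preliminaries}\label{sec:prelim}

\subsection{Pairs of intersecting lines}
The next result isolates the contribution of the points and planes that are incident to many lines.

\begin{proposition}\label{prop:pairs}
Let $\cL$ be a set of $L\geq1$ lines in $\PP^3_\R$ with at most $B$ in any regulus, where $B\geq2\sqrt L$. For a point or plane $f$, let $m(f)$ be the number of lines of $\cL$ incident to $f$. Call $f$ \emph{heavy} if $m(f)>B$, and put $\Sigma=\sum_{f\textup{ heavy}}m(f)^2$. Then the number of pairs $(\ell,\ell')\in\cL^2$ with $\ell\cap\ell'\neq\emptyset$ is $\lesssim(LB+\Sigma)\log^4(2L)$.
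\end{proposition}

\begin{theorem}[{Guth--Katz \cite[Theorems 1.2 and 4.5]{GK15}}]\label{thm:gk}
Given $L$ lines in $\R^3$ with at most $B\geq\sqrt L$ in any plane or regulus, and $k\geq2$, the number of points on at least $k$ of the lines is
\[\lesssim\frac{L^{3/2}}{k^2}+\frac{LB}{k^3}+\frac Lk.\]
\end{theorem}

For $k=2$ this is stated in \cite{GK15} with $B\lesssim\sqrt L$. To pass to general $B$, repeatedly remove the lines in a plane or regulus that contains more than $\sqrt L$ of the remaining lines. Lines removed at the same step create at most $LB$ intersections in total. There are at most $\sqrt L$ steps, and a line that remains after a step meets the surface of that step at most twice.

\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
Work in a generic affine chart. There are $L$ pairs with $\ell=\ell'$, and at most $\Sigma$ pairs that share a heavy point or a heavy plane. We count the other pairs.

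Two planes share at most one line, so any $w$ heavy planes contain at least $wB-\binom w2$ lines. This exceeds $L$ for $w=\lceil\sqrt L\rceil$, so there are at most $\sqrt L$ heavy planes. Let $\cL_0$ consist of the lines in no heavy plane. For $j\geq1$, let $\cL_j$ consist of the lines $\ell$ for which the maximum of $m(f)$ over planes $f\supset\ell$ lies in $(2^{j-1}B,2^jB]$. There are $J\lesssim\log(2L)$ nonempty classes. Every plane contains at most $2^jB$ lines of $\cL_j$, and $2^jB|\cL_j|\leq LB+2\Sigma$. Multiply the bound of Theorem~\ref{thm:gk} for $\cL_j$ by $k$ and sum over $2\leq k\leq\min\{B,L\}$. This shows that the number of pairs of distinct lines of $\cL_j$ meeting at a non-heavy point is
\[\lesssim L^{3/2}\log(2L)+2^jB|\cL_j|+LB\lesssim(LB+\Sigma)\log(2L).\]

Consider a non-heavy point through which some class has at least two lines. The number of pairs meeting there is $O(J^2)$ times the number from the best represented class. These points therefore contribute $\lesssim J^3(LB+\Sigma)\log(2L)$ pairs.

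Every other non-heavy point carries at most $J^2$ pairs, and each of these pairs involves two different classes. So one line of the pair lies in a heavy plane, and by assumption the other line does not lie in that plane. The point is then determined by a heavy plane and a line of $\cL$. These points contribute at most $J^2L^{3/2}$ pairs.
\end{proof}

\subsection{Avoiding quadric cones}
The following is an elementary, degree 2 counterpart of the results on cones in \cite[Section 10]{TYZ26} and \cite{OAI26}.

\begin{proposition}\label{prop:stars}
Let $\cP\subset\R^3$ be a set of $N$ points with at most $N^{2/3}$ on any plane, and at most $N^{2/3}$ on any irreducible curve in $\CC^3$ of degree at most 4. Then there are sets $A_p\subseteq(\cP-p)\setminus\{0\}$, for $p\in\cP$, such that:
\begin{enumerate}[(i)]
\item $\sum_p|A_p|\gtrsim N^2$;
\item no two vectors of $A_p$ are proportional;
\item every nonzero real quadratic form vanishes at $\lesssim N^{2/3}$ vectors of $A_p$.
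\end{enumerate}
\end{proposition}

By a \emph{cone} with \emph{apex} $p\in\R^3$ we mean a surface $\{z\in\CC^3:\varphi(z-p)=0\}$, where $\varphi$ is a nondegenerate real quadratic form. A cone is irreducible, its apex is its only singular point, and every line on it passes through the apex.

\begin{lemma}\label{lem:apex}
Let $\gamma,\gamma'\subset\CC^3$ be distinct irreducible curves, neither of which is a line. Then the apexes of all cones containing $\gamma\cup\gamma'$ lie in one plane.
\end{lemma}

\begin{proof}
We may assume that there are at least two such cones. By B\'ezout's theorem, $\gamma$ and $\gamma'$ are then conics. They lie in planes $Z(l)$ and $Z(l')$, which are distinct because a plane section of a cone has degree at most 2. Fix one of the cones $Z(f_0)$, and let $Z(f)$ be any of them. On the plane $Z(l)$, both $f$ and $f_0$ are nonzero constant multiples of the equation of $\gamma$. So $f-\lambda f_0=lm$ for some $\lambda\neq0$ and some $m$ of degree at most 1. Since $m$ vanishes on $\gamma'$, it is a constant multiple of $l'$.

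Take a nonzero $u\in\CC^3$ parallel to both planes. Then $\partial_uf=\lambda\partial_uf_0$, so $\partial_uf_0$ vanishes at the apex of $Z(f)$. The polynomial $\partial_uf_0$ has degree exactly 1, since the quadratic part of $f_0$ is nondegenerate. Its real zeros therefore lie in a plane.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stars}]
Beck's theorem \cite{Bec83} states that $N$ points with at most $N/2$ on a line span at least $\eta N^2$ lines, for an absolute constant $\eta>0$. For each $p$ and each spanned line through $p$, choose one point $z\neq p$ of $\cP$ on the line and put $z-p$ in $A_p$. Now (ii) holds and $\sum_p|A_p|\geq2\eta N^2$.

Let $k=\lceil KN^{2/3}\rceil$ for a large constant $K$. As long as some cone with apex $p$ contains $k$ points $z$ with $z-p\in A_p$, call these $k$ points a \emph{group} at $p$, record the cone, and delete the $k$ vectors from $A_p$. There are at most $N/k$ groups at each $p$. At the end (iii) holds for nondegenerate forms. It holds for the other forms because their real zeros lie in a union of two planes. It remains to show that fewer than $\eta N^2$ vectors were deleted. Suppose otherwise. The implicit constants below do not depend on $K$.

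For $z\in\cP$, let $G_z$ be the set of $p$ such that $z$ lies in a group at $p$, and let $S(p,z)$ be the cone of that group. At least $\eta N/2$ points $z$ have $|G_z|\geq\eta N/2$. Call a triple $(p_1,p_2,p_3)\in G_z^3$ \emph{isolating} for $z$ if $z$ is an isolated point of $\bigcap_iS(p_i,z)$. An intersection of three quadrics has at most 8 isolated points, so the number of isolating triples, summed over all $z$, is at most $8N^3(N/k)^3\leq8N^4/K^3$. For $K$ large, there are thus at least $\eta N/4$ points $z$ such that $|G_z|\geq\eta N/2$ and at most a quarter of the triples in $G_z^3$ are isolating.

For each such $z$, we can fix distinct $p_1,p_2\in G_z$ so that $(p_1,p_2,p)$ is not isolating for at least half of the $p\in G_z$. For these $p$, the cone $S(p,z)$ contains a component through $z$ of the curve $S(p_1,z)\cap S(p_2,z)$, which has degree at most 4. So there is an irreducible curve $\gamma_z\ni z$ of degree at most 4 with $\gamma_z\subset S(p,z)$ for at least $\eta N/16$ values of $p\in G_z$. Call these pairs $(p,z)$ \emph{good}. The curve $\gamma_z$ is not a line, since such a line would contain all of these points $p$.

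There are $\gtrsim N^2$ good pairs and at most $N^2/k$ groups. By the Cauchy--Schwarz inequality, there are $\gtrsim N^2k$ triples $(p,z,z')$ in which $(p,z)$ and $(p,z')$ are good and $z,z'$ lie in the same group at $p$. If $\gamma_z=\gamma_{z'}$, then $z'\in\gamma_z$, so $z$ leaves at most $N^{2/3}$ choices for $z'$. If $\gamma_z\neq\gamma_{z'}$, then by Lemma~\ref{lem:apex} the pair $(z,z')$ leaves at most $N^{2/3}$ choices for $p$. Hence $N^2k\lesssim N^{8/3}$, which is false for $K$ sufficiently large.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We bound the number of pairs of congruent triangles from below and from above.

\smallskip\noindent\textbf{Initial reductions:}
Pass to the subset $\cP$ given by Theorem~\ref{thm:rich}. This creates no new distances and changes $N$ by a factor $\lx1$, so we may write $N=|\cP|$ from now on. Let $D$ be the number of distinct distances in $\cP$. We must show that $D\gx N^{2/3}$, and we may assume that $D\leq c_0N^{2/3}/\log N$ for a small constant $c_0>0$.

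Any $m\geq2$ coplanar points determine $\gtrsim m/\log m$ distances \cite[Theorem 1.1]{GK15}, so every plane contains at most $N^{2/3}$ points of $\cP$. Next let $\gamma$ be an irreducible curve of degree at most 4 through a point $z\in\cP$. The other points of $\cP$ lie on $D$ spheres centered at $z$, none of which contains $\gamma$. By B\'ezout's theorem, $|\cP\cap\gamma|\leq8D+1\leq N^{2/3}$. We may therefore take sets $A_p$ as in Proposition~\ref{prop:stars}.

The bound on planes also shows that every rigid motion with $|X_g|>2N^{2/3}$ is nondegenerate. Summing Theorem~\ref{thm:rich} over dyadic values of $k$ gives
\begin{equation}\label{eq:third-moment}
\sum_{g:\,|X_g|>2N^{2/3}}|X_g|^3\lx N^4.
\end{equation}

\smallskip\noindent\textbf{The lower bound:}
For $p,q\in\cP$, define
\[\cL_{pq}=\{\ell_{ab}:a\in A_p,\ b\in A_q,\ \norm a=\norm b\}.\]
By Proposition~\ref{prop:stars}(ii), distinct pairs $(a,b)$ give distinct lines. Let $L_{pq}=|\cL_{pq}|$, let $T_{pq}$ be the number of pairs $(\ell,\ell')\in\cL_{pq}^2$ that meet, and put $H=\sum_{p,q}L_{pq}^2$.

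There are $\sum_p|A_p|^2\gtrsim N^3$ triples $(p,a,a')$ with $a,a'\in A_p$. The quantity $H$ counts the ordered pairs of such triples that have the same value of $(\norm a,\norm{a'})$, and there are at most $D^2$ values. By Proposition~\ref{prop:lines}(i), the sum $\sum_{p,q}T_{pq}$ counts those pairs that also have the same value of $\norm{a-a'}$, for which there are at most $D+1$ possibilities. Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:lower}
H\gtrsim\frac{N^6}{D^2}\qquad\text{and}\qquad\sum_{p,q}T_{pq}\geq\frac H{D+1}.
\end{equation}

\smallskip\noindent\textbf{Lines in a regulus:}
We claim that every regulus contains $\lesssim N^{2/3}$ lines of $\cL_{pq}$. Let $V\subset\R^6$ be one of the two subspaces from Proposition~\ref{prop:lines}(iii). We count the pairs $(a,b)\in V\cap(A_p\times A_q)$ with $\norm a=\norm b$ according to the rank of the projection $(a,b)\mapsto a$ on $V$.
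\begin{itemize}
\item If the rank is 3, then $b=Ma$ for a linear map $M$. The nonzero quadratic form $\norm{Ma}^2-\norm a^2$ vanishes at $a$, so there are $\lesssim N^{2/3}$ pairs by Proposition~\ref{prop:stars}(iii).
\item If the rank is 2, then $a$ lies in a plane, which leaves at most $N^{2/3}$ choices. Given $a$, the vector $b$ lies on a line and on a sphere, which leaves at most two choices.
\item If the rank is at most 1, then there is at most one choice of $a$ by Proposition~\ref{prop:stars}(ii). If there is one, then the rank is 1 and $b$ lies in a plane, which leaves at most $N^{2/3}$ choices.
\end{itemize}

\smallskip\noindent\textbf{The upper bound:}
We can now apply Proposition~\ref{prop:pairs} to each nonempty $\cL_{pq}$ with $B=2\sqrt{L_{pq}}+K_0N^{2/3}$, for a suitable constant $K_0\geq2$. By Proposition~\ref{prop:lines}(ii), a heavy point or plane $f$ gives a rigid motion $g(z)=q+U_f(z-p)$ with $(p,q)\in X_g$ and $|X_g|\geq m(f)>2N^{2/3}$. For fixed $p$ and $q$, distinct $f$ give distinct $g$. Therefore
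\[T_{pq}\lx L_{pq}^{3/2}+N^{2/3}L_{pq}+\sum_{\substack{g:\,(p,q)\in X_g\\|X_g|>2N^{2/3}}}|X_g|^2.\]
Sum over the $N^2$ pairs $(p,q)$, using H\"older's inequality for the first two terms and \eqref{eq:third-moment} for the last. With the second bound in \eqref{eq:lower}, we obtain
\[\frac HD\lx N^{1/2}H^{3/4}+N^{5/3}H^{1/2}+N^4.\]
Dividing by $H$ and using the first bound in \eqref{eq:lower} gives
\[\frac1D\lx\frac{D^{1/2}}N+\frac D{N^{4/3}}+\frac{D^2}{N^2}.\]
Whichever term on the right is largest, we conclude that $D\gx N^{2/3}$.
\end{proof}

\appendix

\section{Deferred proof from Section~\ref{sec:motions}}\label{sec:appendix}

We prove Theorem~\ref{thm:joints} by the handicap method of Yu--Zhao \cite{YZ23} and Tidor--Yu--Zhao \cite{TYZ22}, on which the proof in \cite{CY24} is also based.

\begin{proof}[Proof of Theorem~\ref{thm:joints}]
The set $J$ of joints is finite, and we may assume that it is nonempty. Fix an ordering of $J$. At each $z\in J$, fix a basis as in the statement and use the corresponding affine coordinates centered at $z$. Write $F_{z,i}\in\cF_i$ for the four coordinate flats at $z$. Write $\pi_i\colon\Z^6\to\Z^3$ for the projection onto the three coordinates whose index contains $i$.

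Let $\alpha\in\Z^J$. For a nonzero polynomial $f$, let $z$ be the first joint minimizing $\ord_zf-\alpha_z$, where $\ord_z$ is the order of vanishing at $z$. Let $\gamma$ be the lexicographically first exponent among the terms of lowest degree in the expansion of $f$ at $z$. Call $(z,\gamma)$ the \emph{leader} of $f$. Let $G_z(n,\alpha)$ be the set of $\gamma$ such that $(z,\gamma)$ is the leader of a polynomial of degree at most $n$. The leader is the position of the first nonzero entry in a fixed ordering of all the Taylor coefficients. Gaussian elimination therefore gives
\begin{equation}\label{eq:leaders}
\sum_{z\in J}|G_z(n,\alpha)|=\binom{n+6}6.
\end{equation}

\smallskip\noindent\textbf{Balancing:}
Obtain $\alpha'$ from $\alpha$ by raising one entry $\alpha_w$ by 1. For $z\neq w$ we have
\[G_z(n-1,\alpha)\subseteq G_z(n,\alpha')\subseteq G_z(n,\alpha).\]
The second inclusion is immediate. For the first, multiply by an affine function that equals 0 at $w$ and 1 at $z$. Since also $G_w(n-1,\alpha)\subseteq G_w(n,\alpha)$, it follows from \eqref{eq:leaders} that raising $\alpha_w$ increases $|G_w|$ by at most $\binom{n+6}6-\binom{n+5}6=O(n^5)$. It does not increase any other $|G_z|$.

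Put $\theta=\binom{n+6}6/(2|J|)$, and take $n$ so large that this increase is at most $\theta$. Start with $\alpha=0$. As long as some $w$ has $|G_w|<\theta$, raise $\alpha_w$ by 1. A joint that has been raised satisfies $|G_w|<2\theta$ from then on. No entry of $\alpha$ can ever exceed $n$, since then $G_z$ would be empty for every joint $z$ that has not been raised, contradicting \eqref{eq:leaders}. So the process stops, and at that point $|G_z|\geq\theta$ for all $z$. Fix this $\alpha$.

\smallskip\noindent\textbf{Restricting to a flat:}
Fix $i$ and $F\in\cF_i$, and let $J_F=\{z:F_{z,i}=F\}$. If $J_F$ is nonempty, define leaders of polynomials on $F$ in the same way, using the joints in $J_F$ and the same $\alpha$. Suppose that $z\in J_F$ and that $f$ has leader $(z,\gamma)$. Let $\partial$ be the product of partial derivatives in the other three coordinates at $z$, with orders given by the corresponding entries of $\gamma$, and let $t$ be its total order. Passing from $f$ to $(\partial f)|_F$ lowers the order of vanishing by at most $t$ at every point of $J_F$. At $z$ it lowers the order by exactly $t$, and the first exponent of lowest degree becomes $\pi_i\gamma$. Hence $(\partial f)|_F$ has leader $(z,\pi_i\gamma)$. The analogue of \eqref{eq:leaders} on $F$ now gives
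\[\sum_{z\in J_F}|\pi_iG_z|\leq\binom{n+3}3.\]

\smallskip\noindent\textbf{Conclusion:}
Each coordinate is retained by exactly two of the projections $\pi_i$, so Shearer's inequality \cite{CGFS86} gives $|G_z|^2\leq\prod_i|\pi_iG_z|$. By H\"older's inequality,
\[|J|\theta^{1/2}\leq\sum_{z\in J}\prod_{i=1}^4|\pi_iG_z|^{1/4}\leq\prod_{i=1}^4\Big(\sum_{z\in J}|\pi_iG_z|\Big)^{1/4}\leq\binom{n+3}3\prod_{i=1}^4|\cF_i|^{1/4}.\]
Squaring and using $\theta\gtrsim n^6/|J|$, we obtain $|J|\lesssim\prod_i|\cF_i|^{1/2}$.
\end{proof}

\end{document}
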